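\documentclass[12pt]{amsart}

\usepackage{amssymb, amsfonts, amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem{lemm}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{conj}[subsection]{Conjecture}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bF}{\mathbf F}
\newcommand{\bff}{\mathbf f}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\trho}{\tilde\rho}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
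\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\PSp}{\operatorname{PSp}}
\newcommand{\PGSp}{\operatorname{PGSp}}

\title[Noether's problem for simple groups of large rank]
{Noether's problem for finite simple groups of Lie type of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}


\begin{abstract}
We study the varieties $V/G$, where $V$ is a faithful complex
representation of a finite classical group $G$. We prove that there is
an absolute constant $n_0$ such that $V/G$ is not retract rational, and
hence not stably rational, for the linear, unitary, symplectic and
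orthogonal simple groups of dimension $n\ge n_0$ over every finite
field. Thus Bogomolov's stable rationality conjecture fails for all
finite simple groups of Lie type of sufficiently large rank. The
obstruction comes from wild ramification at the defining prime.
\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{1}
\section*{Introduction}

This article concerns Noether's problem for the finite simple groups.
Let $G$ be a finite group and $V$ a faithful complex representation of
$G$. The variety $V/G$ is \emph{stably rational} if its product with
some projective space is rational. It is \emph{retract rational} if the
identity map of a dense open subset factors through an open subset of an
affine space. The first property implies the second, and neither depends
on $V$. Retract rationality is equivalent to the existence of a generic
polynomial for $G$ \cite{Sal2,DeM}.

Saltman \cite{Sal1} found the first groups for which these properties
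fail. His obstruction, the unramified Brauer group, was identified by
Bogomolov \cite{Bog1} with a subgroup $B_0(G)$ of $H^2(G,\Q/\Z)$. Simple
groups were expected to behave better (see \cite{Bog2} and
\cite[Hypothesis 1.1]{BMP}).

\begin{conj}[Bogomolov]\label{conj}
If $G$ is a finite simple group, then $V/G$ is stably rational.
\end{conj}

Bogomolov, Maciel and Petrov \cite{BMP} proved that $B_0(\PSL_n(q))=0$,
and Kunyavski\u{\i} \cite{Kun} extended this to all finite simple
groups. Vanishing results in higher degrees for groups of Lie type were
obtained in \cite{BPT}. Very recently Scavia, Tschinkel and Zhang
\cite{STZ} proved the conjecture for all alternating groups, and asked
for analogous constructions for the groups of Lie type. We show that in
large rank there are none.

\begin{thm}\label{intro}
There is an absolute constant $n_0$ with the following property. Let $q$
be any prime power, let $n\ge n_0$, and let $G$ be one of the simple
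groups
\[
\PSL_n(q),\quad \PSU_n(q),\quad \PSp_n(q),\quad
{\rm P}\Omega^{\epsilon}_n(q).
\]
Then $V/G$ is not retract rational.
\end{thm}

The full statement is Theorem~\ref{main}. It also covers $\GL_n(q)$, and
it shows that these groups have no generic polynomial over any field of
characteristic zero. Together with \cite{STZ}, it decides
Conjecture~\ref{conj} for every simple group containing a sufficiently
large alternating group: the conjecture holds for such a group if and
only if the group is itself alternating. Our constant $n_0$ is very
large, and we have not estimated it. The argument says nothing about
groups of small rank, and it does not decide whether the higher
unramified cohomology of $V/G$ vanishes.

The idea is as follows. If $V/G$ is retract rational and $K\supset\C$,
then every homomorphism $\Gal_K\to G$ is joined to the trivial one by a
family over an open subset of the line. We give $K$ a valuation whose
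residue field is imperfect of characteristic $p$, where $p\mid q$. A
representation modulo $p$ is unipotent on the wild inertia group. Its
blocks next to the diagonal are Kummer classes, and their logarithmic
differentials are matrices of $1$-forms on the residue field. We
construct a representation whose forms can be deformed only by moving a
point on a product of curves of genus at least $3$. This product contains
no rational curves. We deduce that the forms stay constant in a family
over the line, and so never become zero.

Differential forms in characteristic $p$ were brought into rationality
questions by Koll\'ar \cite{Kol}; for Noether's problem see
\cite{AV,EV}. The passage from Galois cohomology to forms on the residue
field goes back to Bloch and Kato \cite{BK}. Wildly ramified Kummer
classes were used to bound essential dimension in \cite{FKW}. Recovering
a field from its Steinberg relations, as we do in Lemma~\ref{web}, is a
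theme of \cite{BT}.

\section{The field $K$ and its logarithmic forms}

Throughout, $q$ is a power of a prime $p$, and $\kappa=\overline{\F}_p$.
A quantity is \emph{bounded} if it has a bound independent of $p$ and
$q$. Tensor products are over $\F_p$ unless otherwise indicated.

\begin{lemm}\label{curves}
There is a finite subset of $\Z[z,y]$ which, for every $p$, contains
polynomials $Q_1,\dots,Q_7$ with the following properties. Each $Q_i$ is
monic in $y$ and irreducible over $\kappa$. The smooth projective curve
$C_i$ over $\kappa$ defined by $Q_i$ has genus $i+2$ and no nontrivial
automorphisms, and $dz,dy$ are nonzero on $C_i$.
\end{lemm}

\begin{proof}
Over any field and for any $g\ge3$, there is a smooth projective
geometrically integral curve of genus $g$ without nontrivial geometric
automorphisms \cite{Poo}. Over a prime field, choose a separating
function $z$ and a primitive element $y$ integral over the polynomial
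ring in $z$. Replace $y$ by $y+z$ if $dy=0$, and over $\Q$ rescale $y$
to clear denominators. The automorphism scheme of a smooth family of
curves of genus at least $2$ is finite and unramified. Hence seven curves
over $\Q$ serve for all but finitely many $p$. For each remaining $p$,
take curves over $\F_p$ and lift their equations.
\end{proof}

Let $k_0$ be the function field of $C_1\times\dots\times C_7$. A rational
map from this product to a curve of genus at least $2$ factors through
one of the projections. Since the genera are distinct,
\begin{equation}\label{aut}
\Aut_\kappa(k_0)=1.
\end{equation}
Let $k$ be a separable closure of $k_0$, let $\Omega^j=\Omega^j_k$, and
let $dk\subset\Omega^1$ be the space of exact forms. On power series in a
variable $s$, the operator $d$ acts coefficientwise.

An isomorphism $\C\simeq\C_p$ gives $\C$ a valuation $v$ with value group
$\Q$ and residue field $\kappa$. Put
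\[
K=\C(z_1,\dots,z_7)[y_1,\dots,y_7]/(Q_1(z_1,y_1),\dots,Q_7(z_7,y_7)).
\]
This is a field. The Gauss valuation of $\C(z_1,\dots,z_7)$ has a unique
extension $v$ to $K$, with value group $\Q$ and residue field $k_0$. We
write $\bar a$ for the residue of a unit $a$. The elements $\bar z_i$
form a $p$-basis of $k$. Call a unit $a$ \emph{regular} if $d\bar a\ne0$,
and call two units $a,b$ \emph{independent} if
$d\bar a\wedge d\bar b\ne0$.

We choose a sequence of regular units which begins with the $z_i,y_i$,
and in which each later term is $1-a$, $ab$ or $a/b$ for earlier terms
$a,b$. For each $i$, write $Q_i=Q_i^+-Q_i^-$, where $Q_i^\pm$ are sums of
monomials with coefficient $1$, repetitions being allowed. Let $z',z''$
be two of the coordinates $z_j$ with $j\ne i$. For each of these
monomials $u$ in $z_i,y_i$, form $z'u$ from $z'$ by successive
multiplications. Then, starting from $b=z''$, use the steps
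\[
b\longmapsto b-z'u=b(1-z'u/b)
\]
to form both sides of the equality
\begin{equation}\label{slp}
z''-z'Q_i^+(z_i,y_i)=z''-z'Q_i^-(z_i,y_i).
\end{equation}
All the new terms are regular, as one sees by differentiating with
respect to $z'$ or $z''$. Let $\cS$ consist of the terms $a$ of this
sequence, the products $az_i$ with $a,z_i$ independent, and $1$ minus
each of these elements. The size of $\cS$ is bounded.

Let $E_0\subset K^*/K^{*p}$ be the span of $\cS$. Put $E=E_0\oplus E_1$,
where $E_1=\F_p$ or $\F_p^2$ is chosen so that $\dim E$ is odd, and fix
$0\ne\eta\in E_1$. Define
\[
\theta:E\longrightarrow\Omega^1,\qquad
\theta(a)=\dlog\bar a\quad(a\in\cS),\qquad\theta(E_1)=0.
\]
Let $R_0\subset\Lambda^2E$ be spanned by $E_1\wedge z_1$,
$E_1\wedge z_2$, and the elements $a\wedge(1-a)$, where $a$ and $1-a$ are
units with classes in $E_0$. Put
\[
R_1=R_0\oplus\la\eta\wedge z_3,\ \eta\wedge z_4,\ \eta\wedge z_5\ra.
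\]
Fix a primitive $p$-th root of unity. Kummer theory and the projection to
$E_0$ give a map $E\to H^1(K,\F_p)$. The cup product on $H^1(K,\F_p)$ is
alternating, since $\C\subset K$. The space $R_1$ maps to zero both in
$H^2(K,\F_p)$ and in $\Omega^2$.

A \emph{lift} will mean a $\kappa$-algebra homomorphism
$\varphi:k_0\to k[[s]]$ congruent to the inclusion modulo $s$. We define
$\theta_\varphi$ like $\theta$, with $\bar a$ replaced by
$\varphi(\bar a)$.

\begin{lemm}\label{web}
Let $\theta':E\to\Omega^1[[s]]$ be a linear map whose values are closed
forms. Assume that $\theta'\equiv\theta\pmod s$ and that
$\Lambda^2\theta'$ vanishes on $R_0$. Then $\theta'=f\theta_\varphi$ for
a lift $\varphi$ and some $f\in1+sk^p[[s]]$.
\end{lemm}

\begin{proof}
The relations $E_1\wedge z_1$ and $E_1\wedge z_2$ give $\theta'(E_1)=0$.
For $a\in\cS$, the form $\theta'(a)$ is nonzero modulo $s$. Hence
$\theta'(1-a)=h_a\theta'(a)$, where $h_a\in k[[s]]$ reduces to
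$\bar a/(\bar a-1)$. Define a unit $a^\sharp$ lifting $\bar a$ by
\[
1/a^\sharp=1-1/h_a.
\]
Since $h_{1-a}=1/h_a$, we have $(1-a)^\sharp=1-a^\sharp$. Closedness
gives $dh_a\wedge\theta'(a)=0$. Thus $\theta'(a)=f_a\dlog a^\sharp$ with
$f_a\equiv1\pmod s$, and $f_{1-a}=f_a$.

Let $a,b,ab\in\cS$ with $a,b$ independent, and put $h=h_{ab}$. The
identity
\[
\frac{1-a}{1-ab}+\frac{a(1-b)}{1-ab}=1
\]
gives an element of $R_0$. Its image is $\theta'(a)\wedge\theta'(b)$
multiplied by
\[
(h_a-h)(h_b-h)+h(1-h).
\]
This factor must vanish, which means that $1-1/h=(1-1/h_a)(1-1/h_b)$.
Hence $(ab)^\sharp=a^\sharp b^\sharp$. Additivity of $\theta'$ now gives
$f_a=f_b=f_{ab}$. Using the products $az_i$, we see that all $f_a$ are
equal to a single series $f$. Moreover $df=0$, because
$df\wedge\dlog z_i^\sharp=0$ for all $i$.

Suppose next that $a,b,ab$ are terms of our sequence and $a,b$ are not
independent. Choose $z_i$ independent of $a$. The pairs $(ab,z_i)$,
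$(az_i,b)$ and $(a,z_i)$ are independent, so again
$(ab)^\sharp=a^\sharp b^\sharp$. Thus $\sharp$ respects every step of the
sequence, and \eqref{slp} gives $Q_i(z_i^\sharp,y_i^\sharp)=0$. The
assignment $\bar z_i\mapsto z_i^\sharp$, $\bar y_i\mapsto y_i^\sharp$
therefore defines a lift $\varphi$, and $a^\sharp=\varphi(\bar a)$ for
all $a\in\cS$.
\end{proof}

The entries of our matrices will be sufficiently general combinations of
the forms $\theta(a)$. We extend $\theta$ linearly to $\kappa\otimes E$.

\begin{defn}
A tuple $(\psi_1,\dots,\psi_l)$ in $\kappa\otimes E$ is \emph{free} if
the equation $\sum c_i\wedge\theta(\psi_i)=0$, with $c_i\in dk$, implies
that all $c_i$ are zero.
\end{defn}

Freeness is the injectivity of a $k^p$-linear map on a space of dimension
$l(p^7-1)$. It is therefore an open condition, whose failure is defined
by minors of degree less than $lp^7$ in the $\psi_i$. It is preserved by
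$\Gal(\kappa/\F_p)$, since the curves and the forms $\theta(a)$ are
defined over $\F_p$.

The forms of a free tuple are linearly independent over $k$. Indeed,
suppose that $\sum f_i\theta(\psi_i)=0$. Multiplying by $h\in k$ and
applying $d$, we get $d(hf_i)=0$ for all $h$, so $f_i=0$.

Let $r\in\{2,3\}$, $m=r\dim E$, $\bF=\F_{q^e}$ and
$\mu\in\bF\setminus\{0,1\}$. To a basis $x^1,\dots,x^m$ of
$(\bF\otimes E)^r$ we attach the set of $m^2$ points
\[
X=\{x^i\}\cup\{x^i+x^j,\ x^i+\mu x^j:\ i<j\}.
\]
By polarization, for every $\psi\in(\bF\otimes E)^r$ there are scalars
$\lambda_x$ such that
\begin{equation}\label{quad}
Q(\psi)=\sum_{x\in X}\lambda_xQ(x)
\quad\text{for all homogeneous quadratic maps }Q.
\end{equation}
The same is true after extending scalars to $\kappa$.

\begin{lemm}\label{free}
There is a bounded $e_0$ such that, for $e\ge e_0$, the basis can be
chosen with the following property. If $\sigma,\sigma':\bF\to\kappa$ are
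embeddings which agree on $\F_q$, and $x,x'\in X$ satisfy
$(\sigma,x)\ne(\sigma',x')$, then the $2r$-tuple $(\sigma x,\sigma'x')$
is free.
\end{lemm}

\begin{proof}
Identify the $\kappa$-span of $z_1,\dots,z_7\in E$ with $\kappa^7$. We
have
\[
dk=\bigoplus_{0\ne\nu\in\F_p^7}k^p\,\bar z^\nu\,\theta(\nu).
\]
Comparing the coefficients of the monomials $\bar z^\nu$, we see that a
tuple in $\kappa^7$ is free if it is linearly independent modulo each
nonzero $\nu\in\F_p^7$.

Let $\phi$ be the $q$-th power map on coordinates, and let $j\ge1$. We
claim that $(\psi,\phi^j\psi)$ is free for some $r$-tuple $\psi$. For
each $\nu$, independence modulo $\nu$ is an open condition on
$\psi\in(\kappa^7)^r$. It holds for $\psi_i=\nu_i+\zeta\nu_{r+i}$, where
$\nu,\nu_1,\dots,\nu_{2r}$ are independent in $\F_p^7$ and
$\zeta^{q^j}\ne\zeta$. Finitely many nonempty open sets meet, so the
claim follows.

Start with any basis and apply a variable matrix $g$. Fix
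$\bF\subset\kappa$. By Galois invariance, it suffices to make
$(gx,\phi^j(gx'))$ free for $0\le j\le e/2$, except when $j=0$ and
$x=x'$. Each of these conditions holds for some $g$ over $\kappa$. For
$x=x'$ this is the claim, and for $x\ne x'$ the pair $(gx,gx')$ can be
prescribed arbitrarily. Each condition is therefore implied by the
nonvanishing of a nonzero polynomial in $g$ of degree at most
$6p^7q^{e/2}$. The product of these polynomials and $\det g$ has degree
at most
\[
6m^4(e+1)p^7q^{e/2}+m.
\]
This is less than $q^e$ once $e$ exceeds a bounded number. The product is
then nonzero at some matrix over $\bF$.
\end{proof}

\section{Classical groups and a unipotent representation}

Let $G_0$ be one of the groups
\[
\SL_n(q),\quad\SU_n(q),\quad\Sp_n(q),\quad\Omega_n^\epsilon(q).
\]
In the orthogonal case with $q$ even we take $n$ even, since then
$\Omega_{2l+1}(q)\simeq\Sp_{2l}(q)$. The natural module is defined over
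$\bff=\F_{q^2}$ in the unitary case and over $\bff=\F_q$ otherwise. The
group $\Sp_n(q)$ with $q$ odd needs a small modification. We call this
the \emph{special case}, and all the others the \emph{general case}.

The proof has three parts:
\begin{itemize}
\item In this section we construct a unipotent representation
$\rho:\Gal_K\to G_0$ and a pair $\Theta$ of matrices of forms.
\item In Section~\ref{sect:def} we show that every formal deformation of
$\Theta$ comes from a lift $\varphi$.
\item In Section~\ref{sect:wild} we follow $\Theta$ along a path of
valuations joining two points of the line, and show that it is constant.
\end{itemize}

Put $r=2$ if $n$ is even and $r=3$ if $n$ is odd. Let $e\ge e_0$ be odd,
and let $X$ be as in Lemma~\ref{free}. Write $x=(x_0,\dots,x_{r-1})$, and
denote the matrix units by $\eps_{ij}$, $0\le i,j<r$. For $x\in X$ we
define symmetric matrices $J_x,\Xi_x$. If $p=2$ and $n$ is even, put
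\[
J_x=\eps_{01}+\eps_{10},\qquad\Xi_x=\eps_{00}.
\]
Otherwise put
\[
J_x=d_x\eps_{00}+\sum_{i\ge1}\eps_{ii},\qquad
\Xi_x=\sum_{i\ge1}(\eps_{0i}+\eps_{i0}),
\]
with $d_x\in\bF^*$ to be chosen below. In both cases
$\eps_{ii}J_x\Xi_x=\eps_{i0}$ for $i\ge1$, and the matrices $J_x^{-1}$,
$\Xi_x$, $\eps_{ii}$ $(i\ge1)$ are linearly independent.

Consider families $S=(S_x)_{x\in X}$ of symmetric $r\times r$ matrices
over $\bF$, with the pairing
\[
[S,S']=\sum_{x\in X}\sum_{i,j}(S_xJ_xS'_x)_{ij}\,x_i\wedge x_j
\ \in\ \bF\otimes\Lambda^2E.
\]
Let $I_x$ be the family with component $J_x^{-1}$ at $x$ and zero
elsewhere, and let $\Xi=(\Xi_x)$. For scalars $\lambda=(\lambda_{x,i})$,
$1\le i<r$, put
\[
U(\lambda)=\Bigl(\sum_{i\ge1}\lambda_{x,i}\eps_{ii}\Bigr)_{x},\qquad
\omega(\lambda)=\sum_{x,i}\lambda_{x,i}\,x_i\wedge x_0.
\]
A symmetric product $S_xJ_xS_x'$ contributes zero to the pairing, so
\begin{equation}\label{pair}
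\begin{gathered}
{}[I_x,S]=[S,I_x]=[\Xi,\Xi]=[U(\lambda),U(\lambda')]=0,\\
{}[U(\lambda),\Xi]=-[\Xi,U(\lambda)]=\omega(\lambda).
\end{gathered}
\end{equation}
By \eqref{quad}, the map $\omega$ is onto $\bF\otimes\Lambda^2E$. Let
$T_0$ be the $\bF$-span of the $I_x$, of $\Xi$, and of all $U(\lambda)$
with $\omega(\lambda)\in\bF\otimes R_0$. For $j=1,2,3$, choose
$U_j=U(\lambda^j)$ with $\omega(\lambda^j)=\eta\wedge z_{j+2}$. Give
$M_0=\bigoplus_{x\in X}\bF^r$ the nondegenerate symmetric form
\[
\la u,u'\ra=\Tr_{\bF/\F_q}\sum_xu_x^{\rm t}J_xu'_x.
\]

Let $D\subset\bF$ be an $\F_q$-subspace. In the general case put
\[
M=M_0,\qquad T=T_0\oplus DU_3.
\]
In the special case, take a symplectic plane $Z$ over $\F_q$ with basis
$h_1,h_2$. Put $M=M_0\otimes_{\F_q}Z$, with the product form, and
\[
T=(T_0\otimes_{\F_q}Z)\oplus(\bF U_1\otimes h_1)
\oplus(\bF U_2\otimes h_2)\oplus(DU_3\otimes h_1).
\]
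Let $T^*$ be the $\F_q$-dual of $T$, and let $W=T\oplus M\oplus T^*$ be
the orthogonal sum of $M$ and the hyperbolic space $T\oplus T^*$.

In the unitary case we now extend scalars to $\bff$, keeping the notation
$T,M,W,\bF$. Since $e$ is odd, $\bF$ is still a field, and
Lemma~\ref{free} applies to its embeddings which agree on $\bff$. The
hermitian form on $W$ is the sesquilinear extension of the given form,
while $\la\,,\ra$ denotes the bilinear extension.

\begin{lemm}\label{dim}
There is an absolute constant $n_0$ such that, for $n\ge n_0$, one can
choose $e$, $D$ and the $d_x$ so that $W$ is the natural module of $G_0$.
\end{lemm}

\begin{proof}
We have $\dim W=ea+2\dim D$, where $a$ is bounded and independent of $e$.
In the general case $a=rm^2+2\dim_\bF T_0$, and in the special case $a$
is twice this number plus $4$. Since $\dim E$ is odd, $a\equiv n\pmod2$.
Let $e$ be the largest odd integer with $ea\le n$. For large $n$ we have
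$e\ge\max(e_0,a)$, and we can take $\dim D=(n-ea)/2<a$.

It remains to obtain each type of quadratic form. For odd $q$, changing
one $d_x$ multiplies the discriminant by an arbitrary norm from $\bF^*$,
hence by an arbitrary element of $\F_q^*$. For even $q$, the form on $M$
is alternating, and it is the polar form of a quadratic form of either
type.
\end{proof}

Let $\cN\subset\GL(W)$ be the group which preserves the flag
\begin{equation}\label{flag}
0\subset T^*\subset M\oplus T^*\subset W
\end{equation}
and acts trivially on its three quotients. Put $H=\Hom_\bff(T,M)$. The
elements of $\cN$ have the form
\[
(S,u,f)\longmapsto(S,\ u+B(S),\ f-\la A(\cdot),u\ra+C(S)),
\]
with $A,B\in H$ and $C\in\Hom_\bff(T,T^*)$. Sending such an element to
$(A,B)$ gives a central extension
\begin{equation}\label{ext}
0\longrightarrow\Hom_\bff(T,T^*)\longrightarrow\cN
\stackrel{\pi}{\longrightarrow}H^{\oplus2}\longrightarrow0.
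\end{equation}
Its cocycle takes $(A,B),(A',B')$ to $-\la A(\cdot),B'(\cdot)\ra$. The
group $\cN\cap G_0$ is the unipotent radical of a parabolic subgroup. Its
image contains every pair $(B,B)$ with $B$ defined over $\F_q$, since the
remaining condition for preserving the form can always be solved for
$C$.

Define $\mathbf B\in H\otimes E$ by $\mathbf B(S)=(S_xx)_{x\in X}$, and
in the special case by $\mathbf B(S\otimes h)=(S_xx)_x\otimes h$. From
now on we put
\[
B=(1\otimes\theta)\mathbf B,\qquad
\Theta=(B,B)\in H^{\oplus2}\otimes\Omega^1.
\]

\begin{lemm}\label{rho}
There is a continuous homomorphism $\rho:\Gal_K\to\cN\cap G_0$ such that
$\pi\rho$ is the Kummer character of $(\mathbf B,\mathbf B)$.
\end{lemm}

\begin{proof}
The obstruction to lifting this character lies in
$H^2(K,G_0\cap\ker\pi)$. This group embeds in $H^2(K,\ker\pi)$, because
$\ker\pi$ is an $\F_p$-vector space with trivial action. By \eqref{ext},
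the image of the obstruction is given, up to sign, by the cup products
$\la\mathbf B(S)\cup\mathbf B(S')\ra$ with $S,S'\in T$. By \eqref{pair}
these come from $\bff\otimes R_1$, so they vanish.
\end{proof}

\section{The pair $\Theta$ and its deformations}
\label{sect:def}

Extend $\delta\in\Hom(E,\bF)$ linearly to $\bF\otimes E$, and define
$B_\delta\in H$ like $\mathbf B$, with $x$ replaced by $\delta(x)$. Put
\[
\Pi=\{(B_\delta,B_\delta)\}\subset H^{\oplus2}.
\]
The entries of the points of $X$ span $\bF\otimes E$, so
$\Pi\simeq\Hom(E,\bF)$. The pair $\Theta$ is the element of
$\Pi\otimes\Omega^1$ corresponding to $\theta$.

Call a pair $(S,S')$ in $T$ \emph{basic} if one of its members lies in
some $\bF I_x$, or if $S=U(\lambda)$ with $\omega(\lambda)=0$ and
$S'\in\bF\Xi$. In the special case the families named here are tensored
with arbitrary vectors of $Z$. By \eqref{pair}, the pairing $[\,,]$
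vanishes on basic pairs.

We shall compute after extending scalars by an embedding
$\tau:\bff\to\kappa$. This loses nothing if all $\tau$ are used, since
$\bff\otimes\Omega^j=\prod_\tau\Omega^j$. Then $M$ splits into
\emph{blocks} $M_\alpha$, indexed by the pairs $\alpha=(\sigma,x)$ with
$x\in X$ and $\sigma:\bF\to\kappa$ extending $\tau$. An element of $T$
becomes a family $(S_\alpha)$ of symmetric matrices, and
\[
B(S)=(S_\alpha\theta(\psi^\alpha))_\alpha,\qquad\psi^\alpha=\sigma x.
\]
We obtain elements $I_\alpha$ supported on one block, and elements
$\Xi_\sigma$, $U_\sigma(\lambda)$ supported on the blocks with a given
$\sigma$. In the special case there is an additional factor $Z$.

\begin{lemm}\label{linear}
Let $(a,b)\in H^{\oplus2}\otimes dk$ satisfy
\begin{equation}\label{lin}
\la a(S)\wedge B(S')\ra+\la B(S)\wedge b(S')\ra=0
\end{equation}
for all basic pairs $(S,S')$.
\begin{enumerate}
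\item The element $b(I_\alpha)$, or $b(I_\alpha\otimes h)$ in the special
case, is supported on the block $\alpha$.
\item Assume in the special case that $a=b$. Then
$(a,b)\in\Pi\otimes dk$.
\end{enumerate}
\end{lemm}

\begin{proof}
We begin with the general case. For the pair $(I_\alpha,I_\beta)$,
equation \eqref{lin} reads
\[
a(I_\alpha)_\beta^{\rm t}\wedge\theta(\psi^\beta)
-b(I_\beta)_\alpha^{\rm t}\wedge\theta(\psi^\alpha)=0.
\]
If $\alpha\ne\beta$, both coefficients vanish by Lemma~\ref{free}. This
proves (1). For $\alpha=\beta$ we get
$a(I_\alpha)=b(I_\alpha)=J_\alpha^{-1}c^\alpha$ with
$c^\alpha\in(dk)^r$. Since $S_\alpha$ is symmetric, the equation for
$(I_\alpha,S)$ is now
\[
(S_\alpha c^\alpha-b(S)_\alpha)^{\rm t}\wedge\theta(\psi^\alpha)=0.
\]
Using also $(S,I_\alpha)$, we obtain
\begin{equation}\label{ab}
a(S)=b(S)=(S_\alpha c^\alpha)_\alpha\quad\text{for all }S.
\end{equation}

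Fix $\sigma$, identify $X$ with $\sigma X$, and write
$c(x)=c^{(\sigma,x)}$. We must find a linear map
$\delta:\kappa\otimes E\to dk$ with $c_i(x)=\delta(x_i)$. The equations
for $(U_\sigma(\lambda),\Xi_\sigma)$ say that
\begin{equation}\label{rel}
\omega(\lambda)=0\quad\Longrightarrow\quad
\sum_{x,i}\lambda_{x,i}
\bigl(c_i(x)\wedge\theta(x_0)-c_0(x)\wedge\theta(x_i)\bigr)=0.
\end{equation}

Take four points $x,x',x+x',x+\mu x'$ of $X$, where $x,x'$ are basis
vectors. The values of any homogeneous quadratic map at these points
satisfy the linear relation with coefficients
$\mu-1,\ \mu-\mu^2,\ -\mu,\ 1$. Apply \eqref{rel} to this relation, for
each $i\ge1$. Since $(x,x')$ is free, we obtain
\begin{align*}
(\mu-1)c(x)-\mu c(x+x')+c(x+\mu x')&=0,\\
(1-\mu)c(x')-c(x+x')+c(x+\mu x')&=0.
\end{align*}
Hence $c(x+x')=c(x)+c(x')$ and $c(x+\mu x')=c(x)+\mu c(x')$. Thus $c$
extends to a linear map on $(\kappa\otimes E)^r$, which we write as
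$c_i(\psi)=\sum_jc_{ij}(\psi_j)$.

The expression in parentheses in \eqref{rel} is now quadratic in $x$. By
\eqref{quad}, it vanishes at every $\psi$ with $\psi_i\wedge\psi_0=0$.
Therefore
\[
c_i(\psi)=\zeta c_0(\psi)\quad\text{whenever}\quad
\psi_i=\zeta\psi_0,\quad\zeta\in\kappa.
\]
This holds first for free $\psi_0$, and then for all $\psi_0$ by
linearity and density. Comparing the coefficients of $1$, $\zeta$ and
$\zeta^2$ gives $c_{ij}=0$ for $j\ne i$, $c_{0j}=0$ for $j\ne0$, and
$c_{ii}=c_{00}$. So $\delta=c_{00}$ has the required property.

In the special case, (1) follows in the same way from the pairs
$(I_\alpha\otimes h,I_\beta\otimes h')$. The entries of $c^\alpha$ now
lie in $\End(Z)\otimes_{\F_q}dk$. If $a=b$, the equations with
$\alpha=\beta$ say that these entries are self-adjoint. The adjoint of an
endomorphism $g$ of a symplectic plane is $\Tr(g)-g$, and $p$ is odd.
Hence the entries are scalar, and the argument continues from \eqref{ab}
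without change.
\end{proof}

Let $\cL=\dlog k[[s]]^*$, an $\F_p$-subspace of $\Omega^1[[s]]$.

\begin{prop}\label{formal}
Let $\Theta'=(A',B')\in H^{\oplus2}\otimes\cL$ satisfy
\[
\Theta'\equiv\Theta\pmod s,\qquad
\la A'(S)\wedge B'(S')\ra=0\quad(S,S'\in T).
\]
In the special case assume that $A'=B'$. Then $\Theta'$ is the element of
$\Pi\otimes\cL$ corresponding to $\theta_\varphi$, for some lift
$\varphi$.
\end{prop}

\begin{proof}
If $\dlog u\equiv0\pmod{s^l}$ with $l\ge1$, then the coefficients
$u_0,\dots,u_{l-1}$ of $u$ lie in $k^p$. The coefficient of $s^l$ in
$\dlog u$ is then the exact form $d(u_l/u_0)$.

Choose a complement $\Pi'$ to $\Pi$ in $H^{\oplus2}$, or in the diagonal
in the special case. Write $\Theta'=\Theta''+\Delta$ with
$\Theta''\in\Pi\otimes\cL$ and $\Delta\in\Pi'\otimes\cL$. Then
$\Delta\equiv0\pmod s$. If $\Delta\ne0$, its leading coefficient lies in
$\Pi'\otimes dk$. The wedge products of both $\Theta'$ and $\Theta''$
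vanish on basic pairs, so this coefficient satisfies \eqref{lin}. This
contradicts Lemma~\ref{linear}. Hence $\Theta'\in\Pi\otimes\cL$.

Thus $\Theta'$ corresponds to a map $\theta':E\to\bF\otimes\cL$. Each
embedding $\sigma:\bF\to\kappa$ gives a map $\theta'_\sigma$ into the
closed forms in $\Omega^1[[s]]$, congruent to $\theta$. The equations for
the pairs $(U(\lambda),\Xi)$ show that $\Lambda^2\theta'_\sigma$ vanishes
on $R_0$. By Lemma~\ref{web},
$\theta'_\sigma=f_\sigma\theta_{\varphi_\sigma}$.

Extend the Cartier operator $\mathcal C$ of $k$ to series of closed forms
by
\[
\mathcal C\Bigl(\sum\beta_is^i\Bigr)=\sum\mathcal C(\beta_i)s^{i/p}.
\]
It satisfies $\mathcal C(f\beta)=f^{1/p}\mathcal C(\beta)$ for
$f\in k^p[[s]]$. It fixes every element of $\cL$, as one checks on the
factors of a product $u_0\prod(1+c_is^i)$. Hence
$\mathcal C\theta'_{\sigma^p}=\theta'_\sigma$, that is,
\[
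f_{\sigma^p}^{1/p}\,\theta_{\varphi_{\sigma^p}}
=f_\sigma\,\theta_{\varphi_\sigma}.
\]
The ratios of the values at $1-a$ and $a$, for $a\in\cS$, give
$\varphi_{\sigma^p}=\varphi_\sigma$. Then $f_{\sigma^p}=f_\sigma^p$.
Frobenius permutes the embeddings of the field $\bF$ cyclically. So all
$\varphi_\sigma$ coincide, and $f_\sigma^{|\bF|}=f_\sigma$. As
$f_\sigma\equiv1\pmod s$, we get $f_\sigma=1$.
\end{proof}

The stabilizer of the flag \eqref{flag} acts on $H^{\oplus2}$ by
conjugation, through its quotient $\GL(T)\times\GL(M)\times\GL(T^*)$.

\begin{lemm}\label{stab}
The stabilizer of $\Theta$ in $\GL(T)\times\GL(M)\times\GL(T^*)$ has
order prime to $p$.
\end{lemm}

\begin{proof}
Let $B^*$ be the matrix of forms $u\mapsto\la B(\cdot),u\ra$ from $M$ to
$T^*$, so that $B^*\wedge B=0$. An element $(g_1,g_2,g_3)$ of the
stabilizer satisfies $g_2B=Bg_1$ and $g_3B^*=B^*g_2$. The map
$S\mapsto B(S)$ is injective, so $g_2$ determines $g_1$ and $g_3$. It
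suffices to show that $g_2$ is diagonalizable over $\kappa$.

Let $\xi$ be a derivation of $k$, and denote the Lie derivative along
$\xi$ by a dot. The entries of $\dot B$ are exact, and
\[
(\dot B^*g_2)\wedge B+B^*\wedge(g_2\dot B)
=g_3(\dot B^*\wedge B+B^*\wedge\dot B)=0.
\]
So Lemma~\ref{linear}(1) applies with $b=g_2\dot B$. We have
\[
\dot B(I_\alpha)=J_\alpha^{-1}d(\iota_\xi\theta(\psi^\alpha)).
\]
The forms of a free tuple are independent, so
$\iota_\xi\theta(\psi^\alpha)$ can be any vector of $k^r$. It follows
that $g_2$ preserves each block $M_\alpha$. This part of the argument
applies in the special case as well.

A combination of the $I_\beta$, the $\Xi_\sigma$, and the
$U_\sigma(\lambda)$ with $\omega(\lambda)\in\kappa\otimes R_1$ can be
supported on a single block $\alpha$ only if it is a multiple of
$I_\alpha$. Indeed, the other blocks show that no $\Xi_\sigma$ occurs and
that $\lambda$ is supported on $\alpha$. Then
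$\sum_i\lambda_{\alpha,i}\,\theta(\psi_i^\alpha)\wedge
\theta(\psi_0^\alpha)=0$, which forces $\lambda=0$.

In the general case it follows that $g_1I_\alpha$ is a multiple of
$I_\alpha$. Hence $g_2$ is scalar on each block, and we are done.

In the special case we get instead $g_2=1\otimes g_\alpha$ on $M_\alpha$,
with $g_\alpha\in\GL_2(\kappa)$, and then
$g_1(S\otimes h)=(S_\alpha\otimes g_\alpha h)_\alpha$. Applying this to
$\Xi_\sigma\otimes h$, we see that $g_\alpha$ depends only on $\sigma$.
Applying it to the $\sigma$-components of $U_1\otimes h_1$ and
$U_2\otimes h_2$, we see from the definition of $T$ that $g_\alpha$
preserves the lines $\kappa h_1$ and $\kappa h_2$. So $g_2$ is again
diagonalizable.
\end{proof}

\section{Wild inertia groups over the line}
\label{sect:wild}

We use the ramification theory of general valuations \cite{EP} and the
following two results.
\begin{itemize}
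\item If $F\supset\C$, the cup product identifies $H^2(F,\F_p)$ with the
quotient of $(F^*/F^{*p})^{\otimes2}$ by the elements $a\otimes(1-a)$
\cite{MS}.
\item Let $(F,w)$ be a finitely generated valued extension of $(\C,v)$.
Suppose that its transcendence degree is the sum of the transcendence
degree of the residue extension and the rational rank of $w(F^*)/\Q$.
Then $F$ is \emph{defectless}: for every finite extension $F'$ one has
$[F':F]=\sum e_if_i$, the sum being over the extensions of $w$
\cite{Kuh}.
\end{itemize}
In particular $(K,v)$ is defectless. A finite extension of a defectless
field is tame at a given valuation if and only if the residue extension
is separable and the ramification index is prime to $p$.

Let $L/K$ be a finite extension, with an extension of $v$ whose residue
field $k_1$ is separable over $k_0$. We regard $k_1$ as a subfield of
$k$. Put $F=L(t)$, and let $\cP$ be the set of valuations $w$ of $F$ such
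that
\[
w\Bigl(\sum a_jt^j\Bigr)=\min_j\bigl(v(a_j)+jw(t)\bigr),\qquad a_j\in L.
\]
Such a valuation is determined by the position of $w(t)$ with respect to
$\Q$. There are two kinds.
\begin{itemize}
\item If $w(t)=\gamma\in\Q$, we have a \emph{Gauss point}, also denoted
by $\gamma$. Its value group is $\Q$. Its residue field is $k_1(\bar t)$,
where $\bar t$ is the residue of a constant multiple of $t$.
\item Otherwise $w$ is a \emph{cut}, with value group $\Q\oplus\Z w(t)$
and residue field $k_1$.
\end{itemize}
The cuts $\gamma^+$ and $\gamma^-$ just above and below $\gamma$ are the
composites of $\gamma$ with the places $\bar t=0$ and $\bar t=\infty$.
The cuts $+\infty$ and $-\infty$ are the composites of the places $t=0$
and $t=\infty$ with $v$. All valuations in $\cP$ are defectless.

Let $\cV$ be the set of their extensions to an algebraic closure of $F$.
We give $\cP$ and $\cV$ the constructible topology, generated by the
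conditions $w(a)\ge0$ and $w(a)>0$. Both spaces are compact and
Hausdorff. For $w\in\cV$, let $P_w\subset D_w\subset\Gal_F$ be the wild
inertia and decomposition groups. Let $F_w$ be the fixed field of $P_w$.
Its residue field $k_w$ is a separable closure of the residue field of
$F$.

The derivations $\partial_i=z_i\,\partial/\partial z_i$ of
$\C(t,z_1,\dots,z_7)$ extend uniquely to its algebraic closure. The field
$F_w$ is the strict henselization of
\[
\C(t^{1/l}:p\nmid l)(z_1,\dots,z_7),
\]
on which $w$ is a Gauss valuation in the $z_i$. Hence the $\partial_i$
preserve the valuation ring of $F_w$. Every element of $F_w^*$ is the
product of a unit and an element killed by all $\partial_i$. We may
therefore define
\[
\dlog_w:H^1(P_w,\F_p)=F_w^*/F_w^{*p}\longrightarrow
\Omega^1_{k_0}\otimes_{k_0}k_w,
\]
\[
\dlog_wa=\sum_i\overline{\partial_ia/a}\,\dlog\bar z_i.
\]
For a unit, this is the logarithmic differential of its residue, with
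$\bar t$ treated as a constant. The map is $D_w$-equivariant and agrees
with $\theta$ on $E_0$. We have $\dlog_wa\wedge\dlog_w(1-a)=0$. By
\cite{MS}, it follows that $\dlog_w$ turns every relation among cup
products into a relation among wedge products.

Put $\Gamma=\PGL(W)$ in the general case and $\Gamma=\PGSp(W)$ in the
special case. We identify $\cN$ with its image in $\PGL(W)$. Let
$\trho:\Gal_F\to\Gamma$ be a continuous homomorphism. If
$\trho(P_w)\subset\cN$, put
\[
\Theta_w=\dlog_w(\pi\trho|_{P_w}).
\]
By \eqref{ext}, this pair $(A',B')$ satisfies
$\la A'(S)\wedge B'(S')\ra=0$ for all $S,S'$. In the special case we also
have $A'=B'$, since a similitude lying in $\cN$ is an isometry.

\begin{defn}
A valuation $w\in\cV$ is \emph{good for $\trho$} if
$\trho(P_w)\subset\cN$ and $\Theta_w=\Theta$. A point of $\cP$ is
\emph{good} if one of its extensions, or equivalently each of them, is
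good for some $\Gamma$-conjugate of $\trho$.
\end{defn}

\begin{lemm}\label{clopen}
The set of good points is open and closed in $\cP$.
\end{lemm}

\begin{proof}
Since $\Gamma$ is finite and $\cV$ is compact, it suffices to show that
the set of $w\in\cV$ which are good for $\trho$ is open and closed. Let
$F'$ be the fixed field of $\trho^{-1}(\cN)$. Choose elements $a_j$ of
$F'$ representing the $\F_p$-coordinates of $\pi\trho$ on $\Gal_{F'}$.
Then $w$ is good if and only if $F'/F$ is tame at $w$ and finitely many
inequalities
\begin{equation}\label{ineq}
w(\partial_ia_j/a_j-c_{ij})>0
\end{equation}
hold. Here the $c_{ij}\in K$ lift the coefficients of $\Theta$.

These inequalities define an open and closed set. Tameness is an open
condition. Indeed, an automorphism $g$ of the Galois closure of $F'/F$
lies outside the wild inertia group if and only if $w(g(b)/b-1)\le0$ for
some $b\ne0$.

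It remains to show that failure of tameness is open. A Gauss point is
isolated in $\cP$ and has finitely many extensions to $F'$. So we may
assume that $w$ lies over a cut. There are two possibilities.

Suppose that some unit $b\in F'$ has residue inseparable over $k_1$. Lift
its minimal polynomial to a monic polynomial $h$ over the valuation ring
of $L$. At every $w'$ with $w'(h(b))>0$, the residue of $b$ is
inseparable over $k_1$ or $k_1(\bar t)$. So $F'/F$ is not tame at $w'$.

Suppose instead that $p$ divides the ramification index. The group
$w(F'^*)/\Q$ is infinite cyclic, so $b^p=tu$ for some $b\in F'$ and some
unit $u$. As above, for all $w'$ near $w$ the element $u$ is a unit whose
residue is algebraic over $k_1$. If $w'$ lies over a cut, then $p$ again
divides the ramification index. If $w'$ lies over a Gauss point, then
$\bar t\bar u$ is a $p$-th power in the residue field of $F'$. This is
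impossible in a separable extension of $k_1(\bar t)$, since there
$\partial/\partial\bar t$ extends and kills $\bar u$. So $F'/F$ is not
tame at $w'$.
\end{proof}

\begin{lemm}\label{cross}
Let $\gamma\in\Q$. If $\gamma^+$ is good, then $\gamma$ and $\gamma^-$
are good.
\end{lemm}

\begin{proof}
After conjugating $\trho$, choose $w^+$ over $\gamma^+$ which is good for
$\trho$. Let $w$ be its coarsening over $\gamma$. Then
$P_w\subset P_{w^+}$, so $\trho(P_w)\subset\cN$. Let $F'$ and $a_j$ be as
in the preceding proof, and let $\Phi\subset k_w$ be the residue field of
$F'$ at $w$. It is a finite separable extension of $k_1(\bar t)$, tame at
the place over $\bar t=0$ defined by $w^+$. This place gives an embedding
\[
\Phi\subset k((s)),\qquad s^l=\bar t,\quad p\nmid l.
\]
Multiplying by complex constants, we may take the $a_j$ to be $w$-units.
Their residues lie in $s^{\Z}k[[s]]^*$, so
$\Theta_w\in H^{\oplus2}\otimes\cL$. The reduction of $\Theta_w$ modulo
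$s$ is $\Theta_{w^+}=\Theta$. By Proposition~\ref{formal}, $\Theta_w$
corresponds to $\theta_\varphi$ for a lift $\varphi$.

The forms $\theta(\psi^\alpha)$ in each block are independent. Hence
$B(S)=0$ implies $S=0$, and $\la B(\cdot),u\ra=0$ implies $u=0$. The same
holds for the two members of $\Theta_w$. It follows that the fixed space
of $\trho(P_w)$ is $T^*$ in $W$, and is $M$ in $W/T^*$. Since $D_w$
normalizes $P_w$, the group $\trho(D_w)$ preserves the flag \eqref{flag}.
Equivariance of $\dlog_w$ gives
\begin{equation}\label{equiv}
g(\Theta_w)=\operatorname{Ad}(\trho(g))^{-1}\Theta_w,\qquad g\in D_w,
\end{equation}
where on the left $g$ acts on the coefficients in $k_w$.

The $\F_p$-span of the coordinates of $\Theta_w$ is $\theta_\varphi(E)$.
By \eqref{equiv} it is stable under $D_w$. Consider the subfield of
$\Phi$ generated over $\kappa$ by the ratios of proportional nonzero
forms in this span. It is contained in $\varphi(k_0)$, because the forms
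$d\varphi(\bar z_i)$ are independent. It contains $\varphi(k_0)$, because
\[
\frac{\theta_\varphi(1-a)}{\theta_\varphi(a)}
=\frac{\varphi(\bar a)}{\varphi(\bar a)-1},\qquad a\in\cS.
\]
So $\varphi(k_0)$ is a $D_w$-stable subfield of $k_w$. By \eqref{aut},
$D_w$ acts trivially on it. Since $D_w$ maps onto
$\Gal(k_w/k_1(\bar t))$, we get $\varphi(k_0)\subset k_1(\bar t)$.

Thus $\varphi$ defines maps $\mathbb P^1_{k_1}\to C_i\times_\kappa k_1$.
They are constant, as each $C_i$ has positive genus. So $\varphi$ takes
values in $k_1$ and equals its reduction modulo $s$. Hence
$\Theta_w=\Theta$, and $\gamma$ is good.

Finally, let $w^-$ be a refinement of $w$ over $\gamma^-$. Then $P_{w^-}$
is a pro-$p$ subgroup of $D_w$. By \eqref{equiv}, $\trho(D_w)$ fixes
$\Theta$. Lemma~\ref{stab} therefore gives $\trho(P_{w^-})\subset\cN$.
The inequalities \eqref{ineq} for $w$ imply those for $w^-$, so
$\gamma^-$ is good.
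\end{proof}

\begin{thm}\label{nopath}
There is no continuous homomorphism $\trho:\Gal_{L(t)}\to\Gamma$,
unramified at $t=0$ and $t=\infty$, whose specialization at $0$ is
conjugate to $\rho|_{\Gal_L}$ and whose specialization at $\infty$ is
trivial.
\end{thm}

\begin{proof}
Suppose that $\trho$ exists. On a decomposition group over $t=0$, a
conjugate of $\trho$ is the pullback of $\rho$. By Lemma~\ref{rho}, the
point $+\infty$ is good. On a decomposition group over $t=\infty$ the map
$\trho$ is trivial. Since $\Theta\ne0$, the point $-\infty$ is not good.

The comparisons of $w(t)$ with rational numbers are continuous and
separate the points of the compact space $\cP$. By Lemma~\ref{clopen},
there are therefore rational numbers $\gamma_1>\dots>\gamma_l$ such that
goodness depends only on the position of $w(t)$ with respect to them. As
$+\infty$ is good, so is $\gamma_1^+$. By Lemma~\ref{cross}, $\gamma_1^-$
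is good, and hence so is $\gamma_2^+$. Continuing in this way, we find
that $-\infty$ is good, a contradiction.
\end{proof}

\section{Simple groups of large rank}

We can now prove the main result, which contains Theorem~\ref{intro}.

\begin{thm}[Main]\label{main}
There is an absolute constant $n_0$ with the following property. Let $q$
be a power of a prime $p$, let $n\ge n_0$, and let $G_0$ be $\SL_n(q)$,
$\SU_n(q)$, $\Sp_n(q)$ or $\Omega_n^\epsilon(q)$. Let $G$ be a quotient
of $G_0$ by a central subgroup, a Sylow $p$-subgroup of $G_0$, or
$\GL_n(q)$. Then, for every faithful complex representation $V$ of $G$:
\begin{enumerate}
\item the variety $V/G$ is not retract rational, and hence not stably
rational;
\item every generically finite dominant rational map from a projective
space to $V/G$ has degree divisible by $p$.
\end{enumerate}
Moreover, $G$ has no generic polynomial over any field of characteristic
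zero.
\end{thm}

\begin{proof}
Take $n_0$ from Lemma~\ref{dim}, increased by one to account for
$\Omega_{2l+1}(q)$ with $q$ even. For $G=\GL_n(q)$ use $G_0=\SL_n(q)$. In
each case, after a conjugation if $G$ is a Sylow subgroup, $G$ contains a
copy of the $p$-group $\cN\cap G_0$ and maps compatibly to $\Gamma$. Thus
$\rho$ defines a $G$-torsor over $K$.

Let $Y\subset V/G$ be a dense open subset over which $V\to V/G$ is a
torsor. By Hilbert's Theorem 90, the twist of $V$ by $\rho$ is an affine
space over $K$, so its $K$-points are dense. Hence, however small $Y$ is,
$\rho$ is the fiber of the torsor at some point of $Y(K)$.

Suppose that (1) or (2) fails. After shrinking $Y$, there is a morphism
$Y'\to Y$, with $Y'$ open in an affine space, which either has a section
or is finite \'etale of degree prime to $p$. Our point then lifts to a
point $a_0\in Y'(L)$, where $[L:K]$ is prime to $p$. Since $K$ is
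defectless, some extension of $v$ to $L$ has residue degree prime to $p$.
Its residue extension is therefore separable.

Choose $a_\infty\in Y'(\C)$; the torsor is trivial at this point. Pull
the torsor back along
\[
t\longmapsto\frac{a_0+ta_\infty}{1+t}
\]
and pass to $\Gamma$. The resulting homomorphism contradicts
Theorem~\ref{nopath}. This proves (1) and (2).

If $G$ had a generic polynomial over a field of characteristic zero, the
quotient of its regular representation would be retract rational over
that field \cite{Sal2,DeM}. A retraction is defined over a finitely
generated subfield, which embeds in $\C$. This contradicts (1).
\end{proof}

\begin{coro}
There is an integer $m_0$ with the following property. If a finite simple
group $G$ contains a subgroup isomorphic to $A_{m_0}$, then $V/G$ is
stably rational if and only if $G$ is an alternating group.
\end{coro}

\begin{proof}
The field $\C(x_1,\dots,x_l)^{A_l}$ is rational for every $l$
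\cite[Theorem 1]{STZ}. By the classification, a finite simple group which
is neither alternating nor covered by Theorem~\ref{main} has a faithful
representation of bounded dimension over some field. For large $m_0$ the
group $A_{m_0}$ has no such representation, since it contains elementary
abelian $2$-groups and $3$-groups of large rank.
\end{proof}

\end{document}
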